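\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj*}{Conjecture}
\newtheorem*{question*}{Question}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{redthm}{Reduction Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{Non-uniqueness in the Bartnik Static Extension Problem\\ for Regions of Euclidean Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

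\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the Bartnik data of a region of Euclidean space need not determine its static vacuum extension. For every sufficiently thin round solid torus in $\R^3$ we construct three asymptotically flat static vacuum extensions besides the flat one. They have positive lapse and positive mass, the topology of the Euclidean exterior, no horizon, and strictly outer-minimizing boundary. One of them becomes arbitrarily close to flat as the torus becomes thin. The uniqueness in Bartnik's static extension conjecture therefore fails for flat, strictly mean convex regions, and neither an outer-minimizing condition nor a weak-field condition restores it. The proof reduces the static equations to elliptic problems on a long cylinder, together with the vanishing of a holomorphic quadratic differential.
\end{abstract}

\tableofcontents

\section{Introduction}

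The Bartnik mass \cite{B1,B2} of a compact Riemannian $3$-manifold of nonnegative scalar curvature is the infimum of the ADM masses of its admissible asymptotically flat extensions. An extension that attains the infimum is expected to match the metric and the mean curvature of the boundary. By work of Corvino \cite{Co} and Anderson and Jauregui \cite{AJ}, it solves the static vacuum equations
\begin{equation}\label{static}
u\Ric_g=\Hess_g u,\qquad \Delta_g u=0 .
\end{equation}

\begin{defn}
Let $\gamma$ be a metric and $H$ a function on a closed surface $\Sigma$. A \emph{static vacuum extension} of the \emph{Bartnik data} $(\gamma,H)$ is an asymptotically flat manifold $(M,g)$ with one end and with boundary $\Sigma$, together with a function $u>0$ tending to $1$ at infinity. The pair $(g,u)$ is required to be smooth up to $\Sigma$, to solve \eqref{static}, and to induce the metric $\gamma$ and the mean curvature $H$ on $\Sigma$. Here the mean curvature is the full trace of the second fundamental form, for the normal pointing into $M$.
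\end{defn}

Bartnik proposed that his mass could be computed by solving this boundary value problem. We quote his conjecture \cite[Conjecture 7]{B2} in the form given in \cite[Conjecture 2]{AH3}.

\begin{conj*}[Static vacuum extension conjecture]
The Bartnik data of a compact $3$-manifold with nonnegative scalar curvature and strictly mean convex boundary have a static vacuum extension, and it is unique up to diffeomorphism.
\end{conj*}

The local theory is well developed. Existence and local uniqueness near the Euclidean ball are due to Miao \cite{M1} and Anderson \cite{A1}. An and Huang treated large classes of Euclidean regions and of static backgrounds \cite{AH1,AH2}, and recently every Euclidean region with connected boundary \cite{AH3}. Ellithy \cite{E} and Alexakis, An, Ellithy and Huang \cite{AAEH} treated every Schwarzschild sphere. In all of these results, uniqueness holds only in a neighbourhood of the background solution.

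Much less is known globally. Anderson \cite{A2} showed that existence fails for certain non-round metrics when the mean curvature is small, and he explains why non-uniqueness is to be expected in that regime. Global uniqueness is known for round data of constant mean curvature under additional hypotheses on the extension, including a stability condition \cite{M2,HW}. Since the counterexamples to existence lie close to horizons, one might hope that the conjecture survives for weak fields. The first test of this hope is the following.

\begin{question*}
Is the Euclidean exterior the only static vacuum extension of the Bartnik data of a strictly mean convex region in $\R^3$?
\end{question*}

\subsubsection*{Summary of Main Results}

The answer is no. Let $T_\eps$ be the set of points within distance $\eps$ of a unit circle in $\R^3$. We show that, for all small $\eps$, the Bartnik data of $T_\eps$ have at least four static vacuum extensions, with masses
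\[
0,\qquad (2\pi+o(1))\,\eps^2,\qquad\text{and twice}\quad \frac{2\pi e^{-2}+o(1)}{\log(1/\eps)} .
\]
The precise statement is in section \ref{main-section}. The new extensions satisfy the usual admissibility conditions: the boundary is strictly outer-minimizing, and no minimal surface encloses it. The second extension differs from a flat exterior by $O(\eps)$. The Bartnik mass of $T_\eps$ is zero, so the mass of an admissible static extension need not be the Bartnik mass, however weak its field is. A further selection principle, such as the strict stability of \cite{AH3}, is indispensable.

The following picture guided the construction, although the proof does not use it. When the Bartnik data are fixed, a thin ring behaves like an elastic body whose energy is the ADM mass. An elastic ring can be rolled about its core, and it has a second equilibrium after half a turn, when its inner and outer equators have changed places. This \emph{everted} state is our weak-field extension. The ring can also be compressed along its length. The resulting pressure gravitates, and the self-attraction balances the pressure when the lapse on the ring is about $e^{-2}$. This happens both with and without eversion.

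\subsubsection*{Comparison with Earlier Work}

We use the conformal form of the static equations, as in \cite{E}, but we work in axisymmetry. Axisymmetric static metrics go back to Weyl, and ring solutions were studied by Bach and Weyl \cite{BW}, Thorne \cite{T}, and Frolov, Israel and Unruh \cite{FIU}. Cederbaum, Rinne and Strehlau \cite{CRS} formulated the axisymmetric extension problem as a free boundary problem in Weyl's coordinates and studied it numerically. Weyl's coordinates are unsuitable around a ring, since the conjugate of the Weyl radius can be multivalued. We use a fixed conformal coordinate instead, and we recover the remaining Einstein equations by the classical Hopf differential argument.

Non-uniqueness, also for flat regions, is discussed in an early preprint of Anderson and Khuri \cite{AK}, in connection with global existence and outer-minimizing extensions. We use nothing from that discussion. Two non-congruent embedded surfaces with the same metric and mean curvature would give two flat extensions, but the compact examples of Bobenko, Hoffmann and Sageman-Furnas \cite{BHS} are only immersed. We know of no earlier construction of a non-flat static vacuum extension of a Euclidean region.

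\begin{remark}
Our boundary is a torus. The conjecture above allows this, but it is often stated only for spheres, as in \cite{A2,E}. We do not decide whether a Euclidean \emph{ball} can have a second extension. We also do not claim that $T_\eps$ has only four.
\end{remark}

\section{Preliminaries}

\subsection{Toroidal Coordinates}

Let $(x,\varphi,y)$ be cylindrical coordinates on $\R^3$, with $x\ge0$ the distance to the axis, and put $\xi=x+iy$ and $r=1+|\xi|$. Define $\zeta=\tau+i\theta$, with $\tau\ge0$ and $\theta\in\R/2\pi\mathbb Z$, by $\xi=\coth(\zeta/2)$. Then $|d\xi|=e^{k_0}|d\zeta|$, where
\begin{equation}\label{k0}
\begin{aligned}
k_0&=-\log(\cosh\tau-\cos\theta)=\log2-\tau+2\sum_{n\ge1}\frac{e^{-n\tau}}{n}\cos n\theta,\\
x&=e^{k_0}\sinh\tau=-\partial_\tau k_0=1+2\sum_{n\ge1}e^{-n\tau}\cos n\theta .
\end{aligned}
\end{equation}
The axis is $\{\tau=0\}$ and infinity is the point $\zeta=0$. For large $\Lambda$ let
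\[
\Omega=\{0\le\tau\le\Lambda\},\qquad \Gamma=\{\tau=\Lambda\}.
\]
The corresponding subset $M_\Lambda$ of $\R^3$ is the closed exterior of a round solid torus. Its outer equator is $\theta=0$.

The symbols $\nabla$, $\Div$ and $\Delta$ refer to the metric $d\tau^2+d\theta^2$, and $D$ is the Euclidean derivative on $\R^3$. We write $\bar v$ for the mean of $v$ over $\theta$, and $\Pi v=v-\bar v$. The integral $\oint$ is taken over $\Gamma$ with respect to $d\theta$. Unless stated otherwise, functions are even in $\theta$.

We look for solutions of the form
\begin{equation}\label{ansatz}
u=e^U,\qquad g=e^{-2U}\big(e^{2K}|d\xi|^2+\rho^2d\varphi^2\big),
\end{equation}
where $\rho$, $U$ and $K$ are functions on $\Omega$. We put $k=K+k_0$ and $\omega=\rho/x$.

\subsection{Parameters and Function Spaces}\label{param}

Fix $\alpha\in(0,1)$, and let $\norm{\cdot}_j$ be the norm of $C^{j,\alpha}(\Gamma)$. H\"older norms on $\Omega$ are taken in the metric $d\tau^2+d\theta^2$. Put
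\[
L=\log(2/\eps),\qquad \lambda=1+\mu/L,
\]
where $\mu>-1$ is fixed. We treat two regimes at once. Each has a small quantity $\eta$ and an interval $I$.
\begin{enumerate}[label=(\Roman*)]
\item Let $d=\sqrt{1+\mu}$, and let $V_0=-1\pm d$ be either root of $V^2+2V=\mu$. Put $\eta=1/L$ and $I=[V_0-d,V_0+d]$.
\item Let $\mu=0$. Put $\eta=\eps$ and $I=[-L\eps,L\eps]$.
\end{enumerate}
Fix a constant $A$, independent of $\eps$, with $A\ge1+\max_IV^2$.

\begin{defn}
Let $\mathcal B$ be the set of tuples $(\Lambda,V,P,q,\kappa)$, consisting of three real numbers and two even functions of $\theta$ with mean zero, such that
\[
|\Lambda-L|\le A,\qquad V\in I,\qquad |P|+\norm{q}_2\le\eta^{3/2},\qquad \norm{\kappa}_2\le\eta^{3/4}.
\]
\end{defn}

With the $C^2$ topology on the last two entries, $\mathcal B$ is compact and convex. Throughout, $\eps$ is small. Constants, and the symbols $O$ and $o$ as $\eps\to0$, are uniform on $\mathcal B$. In both regimes,
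\begin{equation}\label{sizes}
e^{-\Lambda}\le C\eps\le C\eta,\qquad \Lambda\eta\le C,\qquad |V|\le C\Lambda\eta .
\end{equation}

\subsection{The Main Theorem}\label{main-section}

The Bartnik data of $T_\eps$ are
\[
\gamma_\eps=\eps^2d\vartheta^2+(1+\eps\cos\vartheta)^2d\varphi^2,\qquad
H_\eps=\frac1\eps\Big(2-\frac1{1+\eps\cos\vartheta}\Big),
\]
and $H_\eps>0$ for $\eps<1/2$. The boundary of an extension is \emph{strictly outer-minimizing} if every other closed surface enclosing it has larger area.

\begin{mainthm}
For all sufficiently small $\eps>0$, the data $(\gamma_\eps,H_\eps)$ have three static vacuum extensions $(g_j,u_j)$, $j=1,2,3$, on $M=\R^3\setminus\operatorname{int}T_\eps$. They are not flat and are pairwise non-isometric. Their ADM masses $m_j$ and their geometry are as follows.
\begin{enumerate}[label=\textbf{(\alph*)}]
\item In each of them, $\partial M$ is strictly outer-minimizing, and no closed minimal surface encloses $\partial M$.
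\item $m_1=(2\pi+o(1))\eps^2$. There is a diffeomorphism from $M$ to the exterior of a round torus in $\R^3$ under which $|g_1-g_{euc}|+|u_1-1|\le C\eps$.
\item For $j=2,3$, $m_j=(2\pi e^{-2}+o(1))/L$, and $u_j=e^{-2}+o(1)$ on $\partial M$.
\end{enumerate}
\end{mainthm}

The diffeomorphism in (b) turns the boundary through half a turn about the core circle. For this reason there is no conflict with the local uniqueness theorem of \cite{AH3}. The multiplicity is not special to flat data.

\begin{thm}\label{persist}
Fix $\mu>-1$. For all sufficiently small $\eps$, the data $(\gamma_\eps,\lambda H_\eps)$ have four pairwise non-isometric static vacuum extensions on $M$ that satisfy (a). For each root $V_0$ of $V^2+2V=\mu$, two of them have $u=e^{V_0}+o(1)$ on $\partial M$ and mass $(-\pi V_0e^{V_0}+o(1))/L$.
\end{thm}

\section{Solvability of the Linear Problems on $\Omega$}\label{linear}

We now construct $\rho$, $U$ and $K$ from boundary values, with estimates that are uniform in the length $\Lambda$ of the cylinder.

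Given a tuple in $\mathcal B$, write $q=\sum_{n\ge1}q_n\cos n\theta$ and define the harmonic functions
\begin{equation}\label{rho}
p=P\tau+\sum_{n\ge1}q_n\frac{\sinh n\tau}{\sinh n\Lambda}\cos n\theta,\qquad \rho=x+p .
\end{equation}
Then $\norm{\nabla p}_{C^{1,\alpha}(\Omega)}\le C\eta^{3/2}$ and $|p|\le C\Lambda\eta^{3/2}=o(1)$. Hence
\begin{equation}\label{rho-est}
|\rho-1|\le C\big(e^{-\tau}+\Lambda\eta^{3/2}\big)\quad\text{for }\tau\ge1 .
\end{equation}
We have $\omega-1=(p/\sinh\tau)(\cosh\tau-\cos\theta)$, and $p/\sinh\tau$ is smooth and even in $\tau$. So $\omega$ is smooth across the axis, $\omega=1+o(1)$ everywhere, and
\[
|D^j(\omega-1)|\le C_j\eta^{3/2}r^{-2-j}\quad\text{for }\tau\le3 .
\]

\begin{lem}\label{U-lem}
Let $\psi\in C^{2,\alpha}(\Gamma)$. There is a unique solution of $\Div(\rho\nabla U)=0$ with $U|_\Gamma=\psi$ that is smooth across the axis and tends to $0$ at infinity. Its flux $J=\int_0^{2\pi}\rho\,U_\tau\,d\theta$ does not depend on $\tau>0$. With $N=\sup_{\tau\ge1}|\nabla U|+\sup_{\tau=2}|U|$, we have
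\begin{gather}
|D^jU|\le C_jNr^{-1-j}\quad\text{for }\tau\le1,\label{U-out}\\
2\pi\bar\psi=(\Lambda-2)J+O\big(N(1+\Lambda^2\eta^{3/2})\big),\label{U-flux}\\
N+\norm{\nabla U}_{C^{1,\alpha}(\tau\ge1)}\le C\big(|\bar\psi|/\Lambda+\norm{\Pi\psi}_2\big).\label{U-est}
\end{gather}
In particular, $|\nabla U|\le CN$ on all of $\Omega$.
\end{lem}

\begin{proof}
On $M_\Lambda$ the equation reads $D\cdot(\omega DU)=0$. It is uniformly elliptic, and $|\xi|^{-1}-|\xi|^{-3/2}$ is a supersolution outside a fixed ball. This gives existence, uniqueness, and the bound $|U|\le CN/r$ for $\tau\le2$. Scaled interior estimates give \eqref{U-out}. Since $e^{k_0}\le Cr^2$, the last assertion follows.

The divergence theorem shows that $J$ is constant. By \eqref{rho-est},
\[
2\pi\bar U_\tau=J+O\big(N(e^{-\tau}+\Lambda\eta^{3/2})\big)\quad\text{for }\tau\ge1 .
\]
Integrating from $2$ to $\Lambda$ gives \eqref{U-flux}.

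We claim that
\begin{equation}\label{claim}
N\le C\big(|J|+\norm{\Pi\psi}_2\big).
\end{equation}
If not, there is a sequence with $\eps\to0$ and $N=1$ along which $J\to0$ and $\norm{\Pi\psi}_2\to0$. Choose points with $\tau\ge1$ at which one of the two suprema in $N$ is at least $1/3$. By the Schauder estimates, after passing to a subsequence we obtain a $C^2_{loc}$ limit in one of three ways.
\begin{enumerate}[label=(\roman*)]
\item If $\tau$ stays bounded at these points, $U$ converges to a decaying harmonic function $U_\infty$ on the complement of the unit circle in $\R^3$. It has zero flux, and $|\nabla U_\infty|\le1$ for $\tau\ge1$. Zero flux gives $\partial_\tau\bar U_\infty=O(e^{-\tau})$, so $U_\infty$ is bounded. A circle is removable for bounded harmonic functions, so $U_\infty=0$.
\item If $\tau\to\infty$ and $\Lambda-\tau\to\infty$, we translate in $\tau$ and subtract constants. The limit is harmonic on $\R\times S^1$, with bounded gradient and zero flux. It is therefore constant.
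\item If $\Lambda-\tau$ stays bounded, the same procedure gives a harmonic function on a half-cylinder with bounded gradient, zero flux and constant boundary values. It is again constant.
\end{enumerate}
Each case contradicts the choice of the points, which proves \eqref{claim}.

By \eqref{U-flux}, $|J|\le C|\bar\psi|/\Lambda+o(1)N$. We insert this in \eqref{claim} and absorb the last term. The Schauder estimates, applied to $U$ minus suitable constants, then give \eqref{U-est}.
\end{proof}

\begin{lem}\label{K-lem}
Let $S$ be a function on $\Omega$ with $\norm{S}_*:=\sup|S|+\norm{S}_{C^\alpha(\tau\ge1)}<\infty$. Let $\chi=\sum_{n\ge1}\chi_n\cos n\theta\in C^{2,\alpha}(\Gamma)$. There is a unique $K\in C^{1,\alpha}(\Omega)$ with
\[
\Delta K=-S,\qquad K_\tau|_{\tau=0}=0,\qquad \Pi K|_\Gamma=\chi,\qquad K|_{\zeta=0}=0 .
\]
It satisfies
\[
\bar K_\tau(\tau)=-\int_0^\tau\bar S,\qquad \Pi K=K^0+\sum_{n\ge1}\chi_n\frac{\cosh n\tau}{\cosh n\Lambda}\cos n\theta,
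\]
where $\norm{K^0}_{C^{1,\alpha}(\Omega)}+\norm{K^0}_{C^{2,\alpha}(\tau\ge2)}\le C\norm{S}_*$. Moreover $|\nabla K|=O(|\zeta|^\alpha)$ as $\zeta\to0$.
\end{lem}

\begin{proof}
Extend $\Pi S$ to $\R\times S^1$, evenly across $\tau=0$ and oddly across $\tau=\pm\Lambda$. Let $K^0$ be its convolution with
\[
-\frac1{4\pi}\log\big(1-2e^{-|\tau|}\cos\theta+e^{-2|\tau|}\big).
\]
This kernel is the Green function of the cylinder with its mean over $\theta$ removed, and it is integrable. So $|K^0|\le C\sup|S|$, and local $W^{2,p}$ and Schauder estimates give the stated bounds. The additive constant in $\bar K$ is fixed by the condition at $\zeta=0$. The difference of two solutions is harmonic, constant on $\Gamma$, and has zero normal derivative on $\tau=0$, so it vanishes. Finally, $K$ is even in both $\tau$ and $\theta$, so $\nabla K$ vanishes at $\zeta=0$.
\end{proof}

Define two operators on even functions of mean zero by
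\[
\mathcal D\cos n\theta=n\tanh(n\Lambda)\cos n\theta,\qquad
\mathcal Q\cos n\theta=\big(n^2+n\coth(n\Lambda)\big)\cos n\theta .
\]
They differ from $|\partial_\theta|$ and $-\partial_\theta^2+|\partial_\theta|$ by smoothing operators of norm $O(e^{-\Lambda})$. Hence $(\mathcal D+1)^{-1}$ gains one derivative and $\mathcal Q^{-1}$ gains two in H\"older spaces, with bounds independent of $\Lambda$.

\section{Reduction of the Problem}

Let $\sigma\in\{1,-1\}$. The choice $\sigma=-1$ will give the everted solutions.

\begin{redthm}
Let $\rho$ be given by \eqref{rho}, $U$ by Lemma \ref{U-lem}, and $K$ by Lemma \ref{K-lem} with $S=|\nabla U|^2$. Assume that these functions are smooth up to $\Gamma$. Let $R>0$, let $\vartheta(\theta)$ be an odd, orientation-preserving diffeomorphism of the circle with $\vart heta(0)=0$, and put
\[
f=1+\sigma\eps\cos\vartheta,\qquad h=2-1/f .
\]
Suppose that on $\Gamma$
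\begin{align}
\rho e^{-U}&=Rf,\label{B1}\\
e^{k-U}&=R\eps\vartheta',\label{B2}\\
-\partial_\tau(k-2U+\log\rho)&=\lambda h\vartheta',\label{B3}\\
-\rho_{\theta\theta}-k_\tau\rho_\tau+k_\theta\rho_\theta+\rho(U_\tau^2-U_\theta^2)&=0 .\label{B4}
\end{align}
Then $(M_\Lambda,R^{-2}g,u)$, with $g$ and $u$ given by \eqref{ansatz}, is a static vacuum extension of $(\gamma_\eps,\lambda H_\eps)$. Its mass is $-J/(2R)$.
\end{redthm}

\begin{proof}
Put $\tilde g=u^2g$. The equations \eqref{static} are equivalent to $\Ric_{\tilde g}=2\,dU\otimes dU$ and $\Delta_{\tilde g}U=0$. The second of these is $\Div(\rho\nabla U)=0$. The $\varphi\varphi$ component of the first is $\Delta\rho=0$.

On the orbit space, $\Ric_{\tilde g}$ is the Gauss curvature times the metric, minus $\rho^{-1}\Hess\rho$. So the trace of the remaining equation is $\Delta K=-|\nabla U|^2$. Its traceless part is the vanishing of the quadratic differential
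\[
\big(\partial_\xi^2\rho-2\partial_\xi K\,\partial_\xi\rho+2\rho(\partial_\xi U)^2\big)d\xi^2
=\big(\partial_\zeta^2\rho-2\partial_\zeta k\,\partial_\zeta\rho+2\rho(\partial_\zeta U)^2\big)d\zeta^2 .
\]
Write this as $T\,d\xi^2=\mathcal T\,d\zeta^2$. Only the equation $\mathcal T=0$ remains to be proved.

The equations for $\rho$ and $U$, together with $\Delta k_0=0$, give
\[
\partial_{\bar\zeta}\mathcal T=-\tfrac12\,\partial_\zeta\rho\,\big(\Delta K+|\nabla U|^2\big)=0 .
\]
So $\mathcal T$ is holomorphic. The left side of \eqref{B4} is $2\re\mathcal T$, so $\re\mathcal T=0$ on $\Gamma$. Across the axis, $\rho$ is odd in $x$ while $K$ and $U$ are even. Hence
\begin{equation}\label{T-axis}
T=-\tfrac i2\big(\rho_{xy}-K_y\rho_x\big)\quad\text{on the axis}.
\end{equation}
Since $d\xi/d\zeta$ is real there, $\re\mathcal T=0$ on $\{\tau=0\}\setminus\{\zeta=0\}$ as well.

At infinity, $\partial_\xi^2\rho$ and $\rho(\partial_\xi U)^2$ are $O(r^{-3})$, and $\partial_\xi K=O(r^{-2-\alpha})$ by Lemma \ref{K-lem}. Therefore $\mathcal T=O(|\zeta|^{-2+\alpha})$ as $\zeta\to0$. By Schwarz reflection, $\mathcal T$ extends to an elliptic function with periods $2\Lambda$ and $2\pi i$ that has at most one pole per period cell, and that pole is simple. Such a function is constant. The constant is imaginary. It is also real, because $\rho$, $U$ and $k$ are even in $\theta$. Thus $\mathcal T=0$, and \eqref{static} holds off the axis.

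By \eqref{T-axis}, $\rho_xe^{-K}=\omega e^{-K}$ is constant on the axis. It equals $1$, its value at infinity. Now
\[
\tilde g=e^{2K}g_{euc}+\frac{\omega^2-e^{2K}}{x^2}\,(x^2d\varphi)^2 ,
\]
and $\omega^2-e^{2K}$ is smooth, even in $x$, and zero on the axis. So $\tilde g$ is smooth across the axis.

We have $K=O(r^{-1-\alpha})$, and scaled interior estimates give the corresponding bounds on its derivatives. Hence $g=e^{-2U}g_{euc}+O(r^{-1-\alpha})$ with all derivatives. So $g$ is asymptotically flat, and its mass is $\frac1{4\pi}$ times the outward flux of $\omega DU$. This flux is $-2\pi J$.

By \eqref{B1} and \eqref{B2}, $g$ induces the metric $R^2(\eps^2d\vartheta^2+f^2d\varphi^2)$ on the boundary. The mean curvature is $-e^{U-k}\partial_\tau(k-2U+\log\rho)$, which equals $\lambda h/(R\eps)$ by \eqref{B2} and \eqref{B3}. We identify $\partial M_\Lambda$ with $\partial T_\eps$ by $\theta\mapsto\vartheta$ if $\sigma=1$, and by $\theta\mapsto\vartheta+\pi$ if $\sigma=-1$. Then $R^{-2}g$ has the required data.
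\end{proof}

Both identifications extend to diffeomorphisms from $M_\Lambda$ to $\R^3\setminus\operatorname{int}T_\eps$, since they are isotopic to the standard one.

\section{Proof of the Main Theorem}

\subsection{Definition of the Fixed Point Map}

Fix $\sigma$ and one of the regimes of section \ref{param}. To a tuple $(\Lambda,V,P,q,\kappa)\in\mathcal B$ we associate the following objects, in this order.
\begin{enumerate}
\item The function $\rho$ of \eqref{rho}.
\item The diffeomorphism $\vartheta$ with $\vartheta(0)=0$ and $\vartheta'=e^\kappa/\overline{e^\kappa}$, and the corresponding $f$ and $h$.
\item The function $U$ of Lemma \ref{U-lem}, with $\psi=V+\Pi\log(\rho/f)$.
\item The function $K$ of Lemma \ref{K-lem}, with $S=|\nabla U|^2$ and $\chi=\kappa+\Pi(U-k_0)|_\Gamma$.
\item The number $R$ with $\log R=\overline{\log(\rho/f)}-V$, the mean being taken on $\Gamma$.
\end{enumerate}
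Then \eqref{B1} holds. Since $k-U-\kappa$ is constant on $\Gamma$, we also have
\[
e^{k-U}=e^{\mathcal F_1}R\eps\vartheta'
\]
for a number $\mathcal F_1$.

By \eqref{k0} and \eqref{sizes}, $\norm{\Pi\psi}_2\le C\eta$. Lemmas \ref{U-lem} and \ref{K-lem} now give
\begin{equation}\label{basic}
\begin{gathered}
N+\sup_\Omega|\nabla U|+\norm{\nabla U}_{C^{1,\alpha}(\tau\ge1)}\le C\eta,\qquad \norm{S}_*\le C\eta^2,\\
\sup_\Omega|\nabla K|+\norm{\nabla K}_1\le C\big(\eta+\norm{\kappa}_2\big).
\end{gathered}
\end{equation}

We first rewrite \eqref{B4}. This equation holds identically when $\rho=x$, $k=k_0$ and $U=0$. After subtracting that identity, it becomes $-p_{\theta\theta}+p_\tau=\mathcal N_1$, where
\begin{equation}\label{N1}
\mathcal N_1=(1+\partial_\tau k_0)p_\tau-(\partial_\theta k_0)p_\theta+K_\tau\rho_\tau-K_\theta\rho_\theta-\rho(U_\tau^2-U_\theta^2).
\end{equation}
On $\Gamma$ we have $-p_{\theta\theta}+p_\tau=P+\mathcal Qq$.

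Next let $\mathcal E$ be the left side of \eqref{B3} minus the right side, and put $\mathcal F_2=\oint\mathcal E$. By \eqref{k0} and Lemma \ref{K-lem}, $\Pi\mathcal E=-(\mathcal D+1)\kappa+\mathcal N_2$, where
\begin{equation}\label{N2}
\mathcal N_2=-\mathcal D\,\Pi(U-k_0)+\Pi\big(x-K^0_\tau+2U_\tau-\partial_\tau\log\rho\big)-\Pi\big(\lambda h\vartheta'-\kappa\big).
\end{equation}
On $\Gamma$, the quantities $\nabla\rho$, $1+\partial_\tau k_0$, $\partial_\theta k_0$ and $\lambda h-1$ are $O(\eta)$ in $C^{1,\alpha}$. Also $\norm{\vartheta'-1-\kappa}_1\le C\norm{\kappa}_2^2$. Together with \eqref{basic}, this gives
\begin{equation}\label{N-est}
\norm{\mathcal N_1}_0\le C\eta\big(\eta+\norm{\kappa}_2\big)\le C\eta^{7/4},\qquad
\norm{\mathcal N_2}_1\le C\big(\eta+\norm{\kappa}_2^2\big)\le C\eta .
\end{equation}

The conditions \eqref{B1}--\eqref{B4} are therefore equivalent to the system
\begin{equation}\label{system}
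P=\overline{\mathcal N_1},\qquad q=\mathcal Q^{-1}\Pi\mathcal N_1,\qquad \kappa=(\mathcal D+1)^{-1}\mathcal N_2,\qquad \mathcal F_1=\mathcal F_2=0 .
\end{equation}

\subsection{The Two Scalar Equations}

The multiplicity in regime (I) comes from the quadratic polynomial in the next lemma.

\begin{lem}\label{scalar}
Uniformly on $\mathcal B$,
\[
J=\frac{2\pi V}{\Lambda}+o(\eta),\qquad
\mathcal F_2=\frac{2\pi}{\Lambda}\big(V^2+2V-\mu\big)+o(\eta),\qquad
|\mathcal F_1-(L-\Lambda)|\le V^2+o(1).
\]
\end{lem}

\begin{proof}
The first formula follows from \eqref{U-flux}, \eqref{basic} and \eqref{sizes}.

Multiply the equation for $U$ by $U$ and integrate by parts. The axis and infinity contribute nothing, so
\begin{equation}\label{energy}
\int_\Omega\rho S=VJ+\oint\rho\,(\Pi U)\,U_\tau=VJ+O(\eta^2).
\end{equation}
The function $\rho$ is $O(|\zeta|^{-1})$ near $\zeta=0$, so it is integrable there. With \eqref{rho-est} we obtain
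\begin{equation}\label{weights}
\int_\Omega|\rho-1|\,S\le C\eta^2\big(1+\Lambda^2\eta^{3/2}\big),\qquad
\Big|\oint U_\tau-J\Big|\le C\eta\big(\eps+\Lambda\eta^{3/2}\big).
\end{equation}
Both right sides are $o(\eta)$. Hence $\int_\Omega S=2\pi V^2/\Lambda+o(\eta)$ and $\oint U_\tau=2\pi V/\Lambda+o(\eta)$.

We now integrate $\mathcal E$. We have
\[
-\oint K_\tau=\int_\Omega S,\qquad -\oint\partial_\tau k_0=2\pi,\qquad -\oint\partial_\tau\log x=2\pi(1-\coth\Lambda),
\]
and $\oint h\vartheta'=2\pi\big(2-(1-\eps^2)^{-1/2}\big)$. Therefore
\begin{equation}\label{F2}
\mathcal F_2=\int_\Omega S+2\oint U_\tau-\oint\partial_\tau\log\omega
+2\pi(2-\coth\Lambda)-2\pi\lambda\big(2-(1-\eps^2)^{-1/2}\big).
\end{equation}
The third term is $O(\eta^{3/2})$. The last two add up to $-2\pi\mu/L+O(\eps^2)$, which is $-2\pi\mu/\Lambda+o(\eta)$ in both regimes. This proves the second formula.

Finally, take the mean of the logarithm in the definition of $\mathcal F_1$. On $\Gamma$ we have $\bar k_0=\log2-\Lambda$, and $\log R=-V+o(1)$. So
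\[
\mathcal F_1=L-\Lambda+\bar K(\Lambda)+o(1).
\]
By Lemma \ref{K-lem}, $\bar K(0)=-\Pi K|_{\zeta=0}=o(1)$, and
\[
|\bar K(\Lambda)-\bar K(0)|\le\frac{\Lambda}{2\pi}\int_\Omega S=V^2+o(1).\qedhere
\]
\end{proof}

\subsection{Existence of Solutions}

\begin{prop}\label{exist}
In each regime, for each sign $\sigma$ and all small $\eps$, the system \eqref{system} has a solution in $\mathcal B$. For any such solution, $\rho$, $U$, $K$ and $\vartheta$ are smooth up to $\Gamma$, and
\begin{equation}\label{improved}
\norm{\kappa}_2\le C\eta,\qquad |P|+\norm{q}_2\le C\eta^2 .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{scalar} and the choice of $A$, we have $\mathcal F_1<0$ when $\Lambda=L+A$, and $\mathcal F_1>0$ when $\Lambda=L-A$.

In regime (I), the polynomial $V^2+2V-\mu$ takes the values $-d^2$ and $3d^2$ at the two ends of $I$. In regime (II), $\mathcal F_2=(\pm4\pi+o(1))\eps$ at $V=\pm L\eps$. In either case there is a sign $s$ such that $s\mathcal F_2$ is positive at the right end of $I$ and negative at the left end.

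Let $\pi_1$ and $\pi_2$ be the nearest point projections of $\R$ onto $[L-A,L+A]$ and $I$. Define
\[
\Phi(\Lambda,V,P,q,\kappa)=\Big(\pi_1(\Lambda+\mathcal F_1),\ \pi_2(V-s\mathcal F_2),\ \overline{\mathcal N_1},\ \mathcal Q^{-1}\Pi\mathcal N_1,\ (\mathcal D+1)^{-1}\mathcal N_2\Big).
\]
By \eqref{N-est}, $\Phi$ maps $\mathcal B$ to itself when $\eps$ is small.

The map $\Phi$ is continuous. Indeed, take a convergent sequence in $\mathcal B$. By the uniform estimates and the uniqueness statements of section \ref{linear}, $U$ and $K$ converge in $C^2$ near $\Gamma$, after a translation in $\tau$. The integral $\int_\Omega S$ converges by dominated convergence. So $\mathcal F_1$, $\mathcal F_2$, $\mathcal N_1$ and $\mathcal N_2$ converge uniformly. The last two entries of $\Phi$ are bounded in $C^{2,\alpha}$, and hence they converge in $C^2$.

By Schauder's fixed point theorem, $\Phi$ has a fixed point. The sign conditions show that $\Lambda$ and $V$ are interior points of their intervals. Hence $\mathcal F_1=\mathcal F_2=0$, and \eqref{system} holds. The bounds \eqref{improved} follow from \eqref{N-est}, first for $\kappa$ and then for $P$ and $q$.

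For regularity, suppose that $q,\kappa\in C^{j,\alpha}$ with $j\ge2$. Then $U$ and $K$ are $C^{j,\alpha}$ up to $\Gamma$, so $\mathcal N_1\in C^{j-1,\alpha}$ and $q\in C^{j+1,\alpha}$. Since $\vartheta\in C^{j+1,\alpha}$ too, $U$ and $K^0$ are $C^{j+1,\alpha}$ up to $\Gamma$. Therefore $\mathcal N_2\in C^{j,\alpha}$ and $\kappa\in C^{j+1,\alpha}$. Smoothness follows by induction.
\end{proof}

By the Reduction Theorem, each of these solutions gives a static vacuum extension of $(\gamma_\eps,\lambda H_\eps)$. In regime (I), Lemma \ref{scalar} and $\mathcal F_2=0$ force $V=V_0+o(1)$. Hence $R=e^{-V_0}+o(1)$, the boundary value of $u$ is $e^{V_0}+o(1)$, and
\begin{equation}\label{massI}
m=-\frac J{2R}=\frac{-\pi V_0e^{V_0}+o(1)}{L}.
\end{equation}
Let $g_2$ and $g_3$ be the extensions obtained for $\mu=0$, $V_0=-2$ and $\sigma=\pm1$. This proves part (c) of the Main Theorem.

\subsection{The Everted Extension}

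Let $g_1$ be the extension obtained in regime (II) with $\sigma=-1$. We prove part (b).

\medskip\noindent\textbf{Step 1: The field is weak.} By \eqref{improved}, $|p|\le CL\eps^2$, and
\[
\oint\partial_\tau\log\omega=2\pi P+O(L\eps^3)=O(\eps^2).
\]
By \eqref{energy} and \eqref{weights}, $\int_\Omega S=VJ+O(\eps^2)$ and $\oint U_\tau=J+O(\eps^2)$. The equation $\mathcal F_2=0$ and \eqref{F2} then give $(2+V)J=O(\eps^2)$. Hence
\[
J=O(\eps^2),\qquad \int_\Omega S=O(\eps^2).
\]
Now \eqref{U-flux} gives $V=O(\eps)$, so $|U|\le C\eps$ by the maximum principle. Lemma \ref{K-lem} gives $|K|\le C\eps$ and $\bar K_\tau=O(\eps^2)$. Also $\omega=1+O(L\eps^2)$. Therefore
\[
|g-g_{euc}|+|u-1|\le C\eps\quad\text{on }M_\Lambda .
\]
The factor $R^{-2}$ is absorbed by dilating $M_\Lambda$, so this is the estimate in (b). We also have $R=1+o(1)$, and $\mathcal F_1=0$ gives $\Lambda=L+o(1)$.

\medskip\noindent\textbf{Step 2: The first order terms.} We have $2e^{-\Lambda}=\eps+o(\eps)$. On $\Gamma$, up to errors $o(\eps)$ in $C^1$,
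\[
\rho=1+\eps\cos\theta,\qquad \rho_\tau=-\eps\cos\theta,\qquad \Pi k_0=\eps\cos\theta,\qquad f=1-\eps\cos\theta,\qquad \Pi U=2\eps\cos\theta .
\]
The functions $U/\eps$ have bounded gradient, and their flux tends to $0$. We take limits as in the proof of Lemma \ref{U-lem}. By case (i), $U/\eps\to0$ with its derivatives on bounded ranges of $\tau$. Near $\Gamma$, the limit of $(U-V)/\eps$ is the harmonic function on the half-cylinder with bounded gradient, zero flux and boundary values $2\cos\theta$. This function is $2e^{\tau-\Lambda}\cos\theta$. So $U_\tau=2\eps\cos\theta+o(\eps)$ on $\Gamma$.

Inserting these expansions in \eqref{N2}, in the order in which the terms appear there, gives
\[
\mathcal N_2=(-1+1-0+4+1+1)\,\eps\cos\theta+o(\eps)=6\eps\cos\theta+o(\eps).
\]
Hence $\kappa/\eps\to3\cos\theta$. The convergence holds in $C^2$, by \eqref{improved}. It follows that $\chi=4\eps\cos\theta+o(\eps)$, and on $\Gamma$
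\[
K_\tau=4\eps\cos\theta+o(\eps),\qquad K_\theta=-4\eps\sin\theta+o(\eps).
\]

\medskip\noindent\textbf{Step 3: The mass.} Taking the mean of \eqref{N1} gives
\[
P=\overline{K_\tau\rho_\tau-K_\theta\rho_\theta}-\overline{U_\tau^2-U_\theta^2}+o(\eps^2)=-4\eps^2+o(\eps^2).
\]
By \eqref{energy}, $\int_\Omega\rho S=4\pi\eps^2+o(\eps^2)$. The function $S/\eps^2$ is bounded and tends to $0$ at each fixed point. So $\int_\Omega|\rho-1|S=o(\eps^2)$, by \eqref{rho-est} and dominated convergence.

The last two terms of \eqref{F2} add up to $o(\eps^2)$, because $\coth\Lambda$ and $(1-\eps^2)^{-1/2}$ both equal $1+\eps^2/2+o(\eps^2)$. The equation $\mathcal F_2=0$ thus reads
\[
4\pi\eps^2+2\oint U_\tau+8\pi\eps^2=o(\eps^2).
\]
Consequently
\[
J=\oint U_\tau+\oint(\rho-1)U_\tau=-6\pi\eps^2+2\pi\eps^2+o(\eps^2),
\]
and $m_1=-J/(2R)=(2\pi+o(1))\eps^2$. This proves (b).

\subsection{Admissibility of the Extensions}

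We prove (a) for every solution of \eqref{system}. The property is invariant under scaling, so we work with $g$.

The area form of the torus $\{\tau=\text{const}\}$ is $a\,d\theta\wedge d\varphi$, where $a=\rho e^{k-2U}$. By \eqref{k0}, \eqref{basic} and \eqref{improved}, for $\tau\ge3$ we have
\[
\partial_\tau\log a=\coth\tau-2x+o(1)\le\coth3-2\tanh\tfrac32+o(1)<0 .
\]
On $\Gamma$, $a=R^2\eps f\vartheta'=O(\eps)$.

The closed $2$-form $\beta_1=a(\Lambda,\theta)\,d\theta\wedge d\varphi$ restricts to the area form of $\partial M_\Lambda$. Its norm is $a(\Lambda,\theta)/a(\tau,\theta)$, which is less than $1$ for $3\le\tau<\Lambda$.

Let $G$ be the Newtonian potential of the unit circle, and let $\beta_0$ be the multiple of the Euclidean flux form $\ast dG$ that has the same integral over $\partial M_\Lambda$ as $\beta_1$. It is closed, and it is $O(\eps)$ for $\tau\le3$. On the shell $2\le\tau\le3$ we have $\beta_1-\beta_0=d(\Theta\,d\varphi)$, where $\Theta$ is single-valued and is $O(\eps)$ in $C^1$. Cutting off $\Theta$ gives a closed form $\beta$ on $M_\Lambda$. It equals $\beta_0$ for $\tau\le2$ and $\beta_1$ for $\tau\ge3$.

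For $\tau\le3$ we have $g=g_{euc}+o(1)$, so $|\beta|_g\le C\eps$ there. Thus $|\beta|_g<1$ off the boundary. If $\Sigma'$ encloses $\partial M_\Lambda$, Stokes' theorem gives
\[
|\partial M_\Lambda|=\int_{\Sigma'}\beta\le|\Sigma'| ,
\]
with equality only when $\Sigma'=\partial M_\Lambda$. So the boundary is strictly outer-minimizing.

Suppose that a closed minimal surface enclosed the boundary. Then there would be an outermost one \cite[Section 4]{HI}. By a theorem of Huang, Martin and Miao \cite{HMM}, a static potential on an asymptotically flat manifold whose boundary is an outermost minimal surface vanishes on that boundary. This contradicts $u=e^U>0$, and (a) is proved.

\subsection{The Extensions are Distinct}

\begin{lem}\label{distinct}
Extensions obtained with opposite signs $\sigma$ are not isometric.
\end{lem}

\begin{proof}
An isometry between them restricts to an isometry of $\gamma_\eps$. The Gauss curvature of $\gamma_\eps$ is a strictly monotone function of $\cos\vartheta$. So this restriction preserves the outer equator of $\partial T_\eps$ and sends $\partial_\varphi$ to $\pm\partial_\varphi$. A Killing field is determined by its values on the boundary, so the isometry sends $\partial_\varphi$ to $\pm\partial_\varphi$ everywhere.

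It therefore induces a conformal diffeomorphism between the two spaces of nontrivial orbits. These are the annuli $\{0<\tau\le\Lambda\}$, and $\Gamma$ is sent to $\Gamma$. Such a map has the form $(\tau,\theta)\mapsto(\tau,\pm\theta+c)$. It preserves the end $\zeta=0$, so $c=0$. But the point $\theta=0$ of $\Gamma$ is the outer equator of $\partial T_\eps$ when $\sigma=1$, and the inner equator when $\sigma=-1$. This is a contradiction.
\end{proof}

For small $\eps$, the masses satisfy $0<m_1<\min(m_2,m_3)$. So none of $g_1$, $g_2$, $g_3$ is flat, and $g_1$ is not isometric to the other two. Lemma \ref{distinct} separates $g_2$ from $g_3$. This completes the proof of the Main Theorem.

For Theorem \ref{persist}, apply Proposition \ref{exist} in regime (I), with both roots $V_0=-1\pm d$ and both signs $\sigma$. The values of $V_0e^{V_0}$ at the two roots are equal only if $\tanh d=d$, which is impossible for $d>0$. So \eqref{massI} separates the two roots, and Lemma \ref{distinct} separates the two signs. \qed

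\end{document}
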